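\documentclass[12pt, reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Definition}[Proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
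\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fusion in critical percolation]{Fusion in critical percolation and the Virasoro tensor category at central charge $0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO_0$ be the braided tensor category of $C_1$-cofinite modules for the universal Virasoro vertex operator algebra at central charge $0$. Physicists have long predicted that the fusion product of $\cO_0$ describes the joining of two strips of critical percolation. We prove this for site percolation on the triangular lattice. Every finitely presented module $M$ for the Temperley--Lieb category defines percolation transfer matrices, and we show that their low-lying parts converge to an explicit object $\Phi(M)$ of $\cO_0$, with every Virasoro operator obtained as a limit of lattice operators. Our main result is that the percolation amplitude of a domain in which several strips merge converges to a product of the intertwining operators that define the tensor product of $\cO_0$. Thus the scaling limit is a tensor functor. It sends standard modules to the Kac modules $\cK_{1,s}$, and its image contains logarithmic modules. We also prove that traces of the transfer matrices converge to Virasoro characters.
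\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Critical percolation in the plane is the best known candidate for a logarithmic conformal field theory. Cardy \cite{Ca} predicted its crossing probabilities by treating a change of boundary color as a degenerate field for the Virasoro algebra at central charge $0$. Smirnov \cite{Sm} proved the resulting formula for site percolation on the triangular lattice, by an argument in which the Virasoro algebra plays no part.

The physics literature predicts much more than crossing formulas. Following Pasquier and Saleur \cite{PS}, one lets a transfer matrix act on modules for the Temperley--Lieb algebra and expects its low-lying states to form Virasoro modules in the scaling limit. Pearce--Rasmussen--Zuber \cite{PRZ} defined the logarithmic minimal models in this way, percolation being the model at central charge $c_{2,3}=0$. They and Read--Saleur \cite{RS} proposed that fusion in the continuum is the limit of a simple lattice operation, in which two systems are placed side by side. Many conjectures on logarithmic fusion rest on this proposal; see for example \cite{GV, GS, MRR}. Morin-Duchesne--Rasmussen--Ridout \cite{MRR} conjectured further that the limits of the standard modules are the Virasoro Kac modules.

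The continuum side of these predictions is now rigorous. By \cite{CJORY}, the category $\cO_0$ of $C_1$-cofinite Virasoro modules at central charge $0$ has the braided tensor structure of Huang--Lepowsky--Zhang \cite{HLZ}. McRae and Sopin \cite{MS} proved that the Kac module $\cK_{1,2}$ is rigid and determined its tensor products with all Kac modules. Their results agree with the lattice predictions, but they do not involve a lattice.

In this paper, we prove that this tensor structure is the scaling limit of critical site percolation on the triangular lattice. Consider a strip of width $1$ with $N$ free sites in each row, so that the mesh is $\delta=2/(\sqrt{3}(N+1))$. A Temperley--Lieb module $M$ at loop weight $1$ gives a space $E_N(M)$ of link states on a row, and a transfer matrix $T_N$ which adds one random row. It also gives an object $\Phi(M)$ of $\cO_0$, built from tensor powers of $\cK_{1,2}$. Let $E_N^{<R}(M)$ be the sum of the generalized eigenspaces of $T_N$ with eigenvalues of modulus greater than $e^{-\pi\delta R}$, and let $\Phi(M)_{<R}$ be the sum of the conformal weight spaces of weight less than $R$. Our results are as follows.

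\begin{Theorem}\label{thm:main}
Let $R>0$ with $R\notin\frac13\ZZ$. For every finitely presented Temperley--Lieb module $M$ and all large $N$, there are linear isomorphisms $E_N^{<R}(M)\rightarrow\Phi(M)_{<R}$ under which the following hold as $N\to\infty$.
\begin{enumerate}
\item (Theorem \ref{thm:limit}) The operator $(1-T_N)/\pi\delta$ converges to $L_0$.

\item (Theorem \ref{thm:junction}, Corollary \ref{cor:fusion}) The percolation amplitude of a simply connected domain in which $r$ strips merge into one converges to a product of $r-1$ tensor product intertwining operators. In particular, the map that places two rows side by side converges to
\begin{equation*}
w_1\otimes w_2\longmapsto U(f)\,\cY\big(U(\rho_1)w_1,z\big)\,U(\rho_2)w_2 .
\end{equation*}
Here $\cY$ is the universal intertwining operator with values in $\Phi(M_1)\boxtimes\Phi(M_2)$, and the invertible operators $U$ are explicit changes of coordinate.

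\item (Corollary \ref{cor:Ln}) Every Virasoro operator $L_n$ is a limit of lattice operators, obtained from strips with a small dent in the boundary.

\item (Proposition \ref{prop:Phi}, Theorem \ref{thm:trace}) If $M$ is the standard module with $d$ defects, then $\Phi(M)$ is the Kac module $\cK_{1,d+1}$. For every $M$, the trace of $T_N^n$ on $E_N(M)$ converges to the trace of $e^{-\pi tL_0}$ on $\Phi(M)$ when $n\delta\to t>0$.
\end{enumerate}
\end{Theorem}

Parts (1) and (3) identify the scaling limit as a Virasoro module, including its extension structure and the Jordan blocks of $L_0$. Part (2) is the lattice fusion conjecture. It recovers from percolation both the tensor product module and the intertwining operator that defines it. The conjectures in \cite{PRZ, RS, MRR} were formulated for the square lattice, and what we prove is their counterpart for site percolation, without the boundary seams that should produce $\cK_{r,s}$ for $r>1$. The trace formula in part (4) was conjectured for site percolation by Morin-Duchesne--Kl\"umper--Pearce \cite{MKP}, in terms of a double-row transfer matrix with a spectral parameter that we do not consider.

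The closest earlier result to part (2) is the work of Ameen--Kyt\"ol\"a--Park--Radnell \cite{AKPR} on the Ising model in a slit strip. That work, like the lattice Virasoro actions in \cite{GRS, HKV}, relies on free fields, which percolation lacks. For percolation itself, Camia and Feng \cite{CF} proved that certain correlation functions have logarithmic singularities, and Sun--Xu--Zhuang \cite{SXZ} proved annulus crossing formulas related to part (4). In the continuum, Virasoro actions on SLE observables go back to Bauer--Bernard \cite{BB} and Friedrich--Werner \cite{FW}, from whom we take the idea that a small dent gives the stress tensor. Kyt\"ol\"a \cite{Ky} found logarithmic modules among SLE local martingales, in agreement with predictions of Mathieu and Ridout \cite{MR}. The functor $\Phi$ is essentially the one constructed by McRae and Yang \cite{MY} and studied further by Xu \cite{Xu}.

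We now describe the proof. Our main probabilistic input is the theorem of Liu--Peltola--Wu \cite{LPW} on connection probabilities in polygons. Using \cite{MS}, we show that these probabilities are the conformal weight $0$ components of products of $\cK_{1,2}$-intertwining operators. The main difficulty is then to show that the lattice has no low-lying states beyond those seen by the Virasoro algebra, given that $T_N$ is not self-adjoint. For this we explore the interfaces that start from an arbitrary link state. Only boundedly many survive for a macroscopic time, so every state evolves into a mixture of polygons with rough boundary. This makes powers of $T_N$ compact in the limit, in the spirit of the gluing theorem of Schramm and Smirnov \cite{SS}. A sewing formula for two rough polygons then identifies every spectral subspace with a weight space of $\Phi(M)$. We use neither the Bethe ansatz nor any other form of integrability.

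The rest of the paper is organized as follows. In Section \ref{sec:Vir}, we recall what we need about $\cO_0$ and study $\Phi$. In Section \ref{sec:sewing}, we relate intertwining operators to connection probabilities and prove the sewing formula. In Section \ref{sec:lattice}, we define the transfer matrices and carry out the exploration. We prove Theorem \ref{thm:main} in Section \ref{sec:main}, and we discuss open problems in Section \ref{sec:outlook}.

\section{The Virasoro tensor category and Temperley--Lieb modules}\label{sec:Vir}

In this section, we construct the functor $\Phi$ and show that its values are spanned and separated by correlation functions of $\cK_{1,2}$.

\subsection{Kac modules at central charge $0$}

We use the notation of \cite{MS} with $(p,q)=(2,3)$. The Kac module $\cK_{1,s}$ is the quotient of the Verma module of lowest weight
\begin{equation*}
h_{1,s}=\tfrac16(s-1)(s-2)
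\end{equation*}
by its singular vector at level $s$. Its composition factors are simple modules $\cL_{1,s'}$ with $s'\equiv s$ mod $2$, and it surjects onto $\cL_{1,s}$. The unit object of $\cO_0$ is $V=\cK_{1,1}$, with vacuum $\vac$. We write $\cK=\cK_{1,2}$. It is generated by a vector $v$ of weight $0$ with $(L_{-1}^2-\frac23L_{-2})v=0$.

For a module $W$, let $W_{[h]}$ be the generalized $L_0$-eigenspaces and let $\overline{W}=\prod_h W_{[h]}$. For $w\in\overline W$, we write $w_h$ and $w_{<R}$ for the projections to $W_{[h]}$ and $W_{<R}=\bigoplus_{h<R}W_{[h]}$, and we write $\pi_0$ for the projection to $W_{[0]}$. All tensor product intertwining operators are denoted by $\cY$, and they are evaluated at positive numbers using the real logarithm. We suppress unit and associativity isomorphisms. Since $v$ is primary of weight $0$,
\begin{equation}\label{eqn:comm}
[L_n,\cY(v,z)]=z^{n+1}\partial_z\cY(v,z)\qquad(n\in\ZZ).
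\end{equation}

\begin{Theorem}[{\cite[Theorems 5.7, 6.5, Propositions 5.8, 6.10]{MS}}]\label{thm:MS}
The module $\cK$ is rigid and self-dual, with evaluation $e$ and coevaluation $i$ satisfying $e\circ i=\Id_V$. For $s\geq1$, with $\cK_{1,0}=0$, there is an exact sequence
\begin{equation*}
0\longrightarrow\cK_{1,s-1}\xrightarrow{F^-}\cK\boxtimes\cK_{1,s}\xrightarrow{F^+}\cK_{1,s+1}\longrightarrow0
\end{equation*}
in which $F^-=(\Id\boxtimes F^+)\circ(i\boxtimes\Id)$. It splits if $3\nmid s$, and its middle term is logarithmic if $3\mid s$.
\end{Theorem}

In particular, $\cK\boxtimes\cK=i(V)\oplus\cK_{1,3}$. The series $e(\cY(v,z)v)=\sum_k\phi_kz^k$ has $\phi_0\neq0$ by \cite[Section 5.2]{MS}. The singular vector gives $(\frac32k(k-1)+k)\phi_k=\sum_{j\geq1}L_{-j}\phi_{k-j}$, as in \cite[Section 4.1]{MS}. So we may rescale $e$ and $i$ inversely to arrange that
\begin{equation}\label{eqn:norm}
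\cY(v,z)v=i(\vac)+O(z^{1/3}),\qquad e(\cY(v,z)v)=\vac+\tfrac15z^2L_{-2}\vac+O(z^3).
\end{equation}

\subsection{Temperley--Lieb modules}

Let $D(k,l)$ be the set of non-crossing pairings of $k$ points on the left side and $l$ points on the right side of a rectangle, with both sets numbered from the bottom. Diagrams are composed by concatenating them and erasing closed loops. The Temperley--Lieb category $\TL$ has objects $k\in\ZZ_{\geq0}$ and morphism spaces $\TL(k,l)=\mathbb{C}D(k,l)$. It is monoidal under stacking. We write $\alpha^*\in D(l,k)$ for the mirror image of $\alpha\in D(k,l)$. The diagram $\mathrm{cup}_j\in D(k,k+2)$ creates a link between the points $j$ and $j+1$, and $\mathrm{cap}_j=\mathrm{cup}_j^*$. By Theorem \ref{thm:MS}, there is a monoidal functor $F:\TL\rightarrow\cO_0$ which sends $k$ to $\cK^k=\cK^{\boxtimes k}$, cups to $i$, and caps to $e$.

The representable functors are $P_d=\TL(d,-)$. By a \emph{Temperley--Lieb module} we always mean the cokernel $M$ of a map between finite direct sums of the $P_d$, with all $d$ of the same parity. We call this the parity of $M$. The \emph{standard module} $S_d$ is the quotient of $P_d$ by the diagrams with fewer than $d$ through-strands, that is, by the diagrams $\beta\circ\mathrm{cap}_j$.

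The \emph{lattice fusion} $M*M'$ is defined by the universal family of bilinear maps
\begin{equation*}
M(k)\times M'(k')\rightarrow(M*M')(k+k'),\qquad(m,m')\mapsto m\cdot m',
\end{equation*}
compatible with diagrams acting on each factor. It is right exact in each variable, and $P_d*P_{d'}=P_{d+d'}$. This is the induction product of \cite{RS, GV, GS}, taken for all numbers of strands at once.

\begin{Definition}
The Virasoro module $\Phi(M)$ is the quotient of $\bigoplus_k\cK^k\otimes M(k)$ by the relations $F(\alpha)w\otimes m=w\otimes\alpha^*m$, for $\alpha\in D(k,k')$, $w\in\cK^k$, and $m\in M(k')$.
\end{Definition}

The functor $\Phi$ is right exact, and $w\otimes\beta\mapsto F(\beta^*)w$ identifies $\Phi(P_d)$ with $\cK^d$. Hence $\Phi(M)$ is an object of $\cO_0$, with weights in $\frac13\ZZ_{\geq0}$.

We will often \emph{bend} a diagram in $D(0,l+k)$ into one in $D(k,l)$. The first $l$ points, in reverse order, become the right points, and the last $k$ points become the left points.

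\begin{Proposition}\label{prop:Phi}
\begin{enumerate}
\item $\Phi(S_d)\cong\cK_{1,d+1}$.
\item There is a natural isomorphism $\Phi(M)\boxtimes\Phi(M')\cong\Phi(M*M')$ under which
\begin{equation*}
\cY(w\otimes m,z)(w'\otimes m')=\cY(w,z)w'\otimes m\cdot m'.
\end{equation*}
\item If $l$ has the parity of $M$, then $(\cK^l\boxtimes\Phi(M))_{[0]}\cong M(l)$ naturally, and $\pi_0L_n=0$ on $\cK^l\boxtimes\Phi(M)$ for all $n\leq1$.
\item $\Phi$ is fully faithful on the modules of each parity.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1) We have $\Phi(S_d)=\cK^d/\sum_j\mathrm{Im}\,F(\mathrm{cup}_j)$. We claim that iterating $F^+$ identifies this with $\cK_{1,d+1}$, which is clear for $d\leq1$. If the claim holds up to $d$, then the quotient of $\cK^{d+1}$ by the cups with $j\geq2$ is $\cK\boxtimes\cK_{1,d+1}$, by right exactness. The image of $F(\mathrm{cup}_1)$ in this quotient is $\mathrm{Im}\,F^-$. Theorem \ref{thm:MS} now gives the claim for $d+1$.

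(2) This holds for representable modules, and both sides are right exact.

(3) Let $n$ be even. Since $\cK\boxtimes-$ is exact, $\cK^n$ has a filtration by modules $\cK_{1,s}$ with $s$ odd, with the multiplicities given by the Clebsch--Gordan rule. In particular $V$ occurs $|D(0,n)|$ times. We have $V_{[1]}=0$, $h_{1,3}=\frac13$, and $h_{1,s}\geq2$ for $s\geq5$. So $\cK^n_{[1]}=0$ and $\dim\cK^n_{[0]}=|D(0,n)|$. For $n\geq2$, part (1) shows that $\cK^n_{[0]}$ is spanned by the images of $\cK^{n-2}_{[0]}$ under cups. By induction, $\alpha\mapsto F(\alpha)\vac$ is a surjection, and hence an isomorphism,
\begin{equation}\label{eqn:weight0}
\TL(0,n)\cong\cK^n_{[0]} .
\end{equation}
It follows that $L_0$ vanishes on $\cK^n_{[0]}$, so $\pi_0L_j=0$ for $j\leq1$. Bending now identifies $\cK^{l+k}_{[0]}$ with $\TL(k,l)=P_k(l)$, and it turns $\Id\boxtimes F(\alpha)$ into precomposition with $\alpha^*$. This proves (3) for representable modules, naturally in the module. The general case follows by right exactness.

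(4) Every weight $0$ vector of $\cK^l\boxtimes\Phi(M)$ is killed by all $L_n$ with $n\geq-1$. So rigidity and (3) give
\begin{equation*}
\Hom(\cK^l,\Phi(M))\cong\Hom(V,\cK^l\boxtimes\Phi(M))\cong M(l)=\Hom(P_l,M).
\end{equation*}
The inverse sends $m$ to the map $w\mapsto w\otimes m$, and so is induced by $\Phi$. Now take a presentation of the source module.
\end{proof}

\subsection{Correlation functions}

For $x_1>\dots>x_k>0$, define
\begin{equation*}
G(x)=\cY(v,x_1)\cdots\cY(v,x_k)\vac\in\overline{\cK^k}.
\end{equation*}
Its components are real analytic. The formula $G(x+u)=e^{uL_{-1}}G(x)$ extends $G$ to all decreasing real tuples. By \eqref{eqn:comm},
\begin{equation}\label{eqn:Ward}
L_nG(x)=\sum_jx_j^{n+1}\partial_jG(x)\quad(n\geq-1),\qquad G(sx)=s^{L_0}G(x)\quad(s>0).
\end{equation}

We use the convergence and associativity of intertwining operators in $\cO_0$ \cite{HLZ, CJORY}; see \cite{Mo} for arbitrary bracketings. In particular, if $z_1>\dots>z_r=0$ and the tuples $x^{(1)},\dots,x^{(r)}$ are small, then
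\begin{equation}\label{eqn:OPE}
G(z_1+x^{(1)},\dots,z_r+x^{(r)})=\cY(G(x^{(1)}),z_1)\cdots\cY(G(x^{(r-1)}),z_{r-1})\,G(x^{(r)}).
\end{equation}
The right side is a sum over homogeneous components of the $G(x^{(j)})$, and it converges absolutely and locally uniformly in each weight space. Now $s^{L_0}$ acts in weight $h$ by $s^h$ times a polynomial in $\log s$ of bounded degree. So if we replace $x^{(j)}$ by $s_jx^{(j)}$ and $R\notin\frac13\ZZ$, the terms involving a component of weight greater than $R$ sum to $O(\max_js_j^R)$, locally uniformly in the other variables.

Let $l$ have the parity of $M$, and let $y_1>\dots>y_l>0$. Using Proposition \ref{prop:Phi}(3), define
\begin{equation*}
\Theta_y:\Phi(M)\rightarrow M(l),\qquad\Theta_y(w)=\pi_0\big(\cY(v,y_1)\cdots\cY(v,y_l)w\big).
\end{equation*}
For $M=P_k$ this is a map $\cK^k\rightarrow\TL(k,l)$. By naturality, $\Theta_y(w\otimes m)=\Theta_y(w)m$ in general. Proposition \ref{prop:Phi}(3) and \eqref{eqn:comm} give
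\begin{equation}\label{eqn:Ward2}
\Theta_y(L_nw)=-\sum_jy_j^{n+1}\partial_j\Theta_y(w)\qquad(n\leq1).
\end{equation}

\begin{Lemma}\label{lem:span}
\begin{enumerate}
\item The vectors $G(x)_h\otimes m$ with $x_1>\dots>x_k>0$ span $\Phi(M)$.
\item A homogeneous vector of $\Phi(M)$ which is killed by every $\Theta_y$ is zero.
\end{enumerate}
\end{Lemma}
\begin{proof}
For any $X$ in $\cO_0$, the components of the vectors $\cY(v,z)w$ with $w\in X$ span a submodule of $\cK\boxtimes X$, by \eqref{eqn:comm}. This submodule is everything, by the iterate formula and the surjectivity of $\cY$. By induction,
\begin{equation}\label{eqn:spanning}
\cK^l\boxtimes X\text{ is spanned by the components of }\cY(v,y_1)\cdots\cY(v,y_l)w,\quad w\in X.
\end{equation}
Taking $X=V$ and using \eqref{eqn:comm} again, we see that the components of $G(x)$ generate $\cK^k$ as a Virasoro module.

(1) It now suffices to show that the span $X$ of the given vectors is a submodule. By \eqref{eqn:Ward}, it is stable under $L_n$ for $n\geq-1$. Put $L(u)=\sum_nL_nu^{-n-2}$. For large $u$ and small $\eps$, \eqref{eqn:norm} and \eqref{eqn:OPE} give
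\begin{equation*}
G(u+\eps,u,x)\otimes\mathrm{cup}_1m=\big(1+\tfrac15\eps^2L(u)+O(\eps^3)\big)G(x)\otimes m .
\end{equation*}
Extracting the coefficient of $\eps^2u^0$ in each weight space shows that $X$ is stable under $L_{-2}$, and hence under all $L_n$.

(2) Let $X$ be the span of the homogeneous vectors killed by every $\Theta_y$. By \eqref{eqn:Ward2}, it is stable under $L_n$ for $n\leq1$. For $w\in X$, apply $e$ to the first two factors in $\Theta_{(u+\eps,u,y)}(w)=0$. As above, this gives $\pi_0(L_n\cY(v,y_1)\cdots\cY(v,y_l)w)=0$ for all $n$. Then \eqref{eqn:comm} gives $\Theta_y(L_nw)=0$, so $X$ is a submodule.

Since $\cK^l$ is rigid, $\cK^l\boxtimes X$ embeds in $\cK^l\boxtimes\Phi(M)$. So \eqref{eqn:spanning} shows that $(\cK^l\boxtimes X)_{[0]}=0$ whenever $l$ has the parity of $M$. If $X\neq0$, it has a simple quotient $\cL_{1,l+1}$ for some such $l$. But by Proposition \ref{prop:Phi}(1),
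\begin{equation*}
\Hom(V,\cK^l\boxtimes\cL_{1,l+1})\cong\Hom(\cK^l,\cL_{1,l+1})\neq0 .
\end{equation*}
So a quotient of $\cK^l\boxtimes X$ has a non-zero vector of weight $0$, which is a contradiction.
\end{proof}

\section{Connection probabilities and sewing}\label{sec:sewing}

Here we show that the functions $\pi_0G$ are limits of percolation probabilities. We then expand the connection probabilities of a long strip with two rough ends in terms of the Virasoro algebra.

\subsection{Connection probabilities}

We identify sites of the triangular lattice with faces of the hexagonal lattice. A \emph{lattice polygon} is a simply connected union $\Omega$ of hexagons whose boundary is divided by $n$ marked vertices into arcs, colored alternately black and white. Color the hexagons of $\Omega$ black or white, independently and with equal probabilities. The interfaces between the two colors pair up the marked points. Numbering these points clockwise, we obtain a random element of $D(0,n)$. Let $P(\Omega)\in\TL(0,n)$ be its expectation.

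Lattice polygons $\Omega_N$ with mesh tending to $0$ \emph{converge} to a marked domain $\Omega$ if they do so in the Carath\'eodory sense. This means that there are conformal maps from the upper half-plane $\HH$ onto $\Omega_N$ which converge locally uniformly to a conformal map onto $\Omega$, and that the preimages of the marked points converge to distinct points $x_1>\dots>x_n$.

The \emph{pure partition functions} $Z_\alpha(x)$ of $\mathrm{SLE}_6$, for $\alpha\in D(0,n)$, are characterized by $Z_\emptyset=1$ and the following properties \cite{FK, LPW}:
\begin{enumerate}
\item[(a)] They are M\"obius invariant, and $3\partial_j^2Z_\alpha+\sum_{k\neq j}\frac{2}{x_k-x_j}\partial_kZ_\alpha=0$ for every $j$.
\item[(b)] They are bounded by a constant times a power of $(x_1-x_n)/\min_j(x_j-x_{j+1})$.
\item[(c)] When $x_j$ and $x_{j+1}$ tend to a common point distinct from the others, $Z_\alpha$ tends to $Z_\beta$ evaluated at the remaining points if $\alpha=\mathrm{cup}_j\circ\beta$, and it tends to $0$ if $\alpha$ does not link $j$ to $j+1$.
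\end{enumerate}
We put $Z(x)=\sum_\alpha Z_\alpha(x)\alpha$.

\begin{Theorem}[{\cite[Theorem B.1]{LPW}}]\label{thm:LPW}
If uniformly bounded lattice polygons $\Omega_N$ converge as above, then $P(\Omega_N)\rightarrow Z(x)$.
\end{Theorem}

\begin{Remark}\label{rem:rough}
We will apply this theorem to limit domains with no boundary regularity. That case reduces to the smooth one, as follows. Parametrize by the unit disc, and let $\Omega'$ be the image of the disc of radius $1-\eta$, with the marked points moved radially. The pairing is determined by which pairs of black arcs are joined by a black path. Fix two black arcs. Form one quadrilateral from $\Omega_N$ by removing conformal collars of width $2\eta$ around these two arcs, and another by removing such collars around the two complementary arcs. The crossing events in $\Omega_N$ and in a lattice approximation of $\Omega'$ both lie between the crossing events of these two quadrilaterals. Cardy's formula holds for arbitrary bounded Carath\'eodory limits \cite[Theorem 1]{KhS}. So the two pairings agree with probability tending to $1$ as $N\to\infty$ and then $\eta\to0$.

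We also allow $\Omega_N$ to have finitely many straight half-infinite strips as ends, each with both sides of one color. By the Russo--Seymour--Welsh (RSW) estimates, a path of that color cuts across such an end before distance $b$, except with probability $O(e^{-cb})$. So we can truncate the ends and then let $b\to\infty$.
\end{Remark}

\begin{Proposition}\label{prop:Z}
Under the identification \eqref{eqn:weight0}, we have $\pi_0G(x)=Z(x)$.
\end{Proposition}
\begin{proof}
We check that $Z'=\pi_0G$ has properties (a)--(c). Since $\pi_0L_n=0$ for $n\leq1$, \eqref{eqn:Ward} gives M\"obius invariance. Inserting $(L_{-1}^2-\frac23L_{-2})v=0$ at $x_j$ and using the iterate and commutator formulas gives the BPZ equation
\begin{equation*}
\partial_j^2Z'=\frac23\sum_{k\neq j}\frac{1}{x_j-x_k}\partial_kZ'.
\end{equation*}
This proves (a). Property (c) follows from \eqref{eqn:OPE} and \eqref{eqn:norm}.

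For (b), write $\partial_I=\prod_{j\in I}\partial_j$ for $I\subseteq\{1,\dots,n\}$. By the BPZ equations and induction on $p$, each derivative of $Z'$ of order $p$ is a combination of the $\partial_IZ'$ with $|I|\leq p$. The coefficients are homogeneous polynomials of degree $p-|I|$ in the $1/(x_j-x_k)$. Let $\mu(x)=\min_j(x_j-x_{j+1})$. Then the vector $A=(\mu^{|I|}\partial_IZ')_I$ satisfies $|\nabla A|\leq C\mu^{-1}|A|$ almost everywhere along any line segment. By invariance we may take $x_1=1$ and $x_n=0$. Join $x$ by a segment to the equally spaced configuration. Since $\mu$ is concave, the integral of $\mu^{-1}$ along this segment is $O(1+|\log\mu(x)|)$. Gronwall's inequality now gives (b).
\end{proof}

\subsection{Changes of coordinate}

For a series $\xi=\sum_n\xi_nz^{n+1}$, put $L(\xi)=\sum_n\xi_nL_n$. Let $W$ be an object of $\cO_0$. The $L_n$ with $n<0$ exponentiate to a representation $U$ on $\overline W$ of the group of series $f(z)=z+a_0+a_1z^{-1}+\cdots$. The $L_n$ with $n\geq0$ exponentiate to a representation $U$ on $W$ of the group of series $\rho(z)=b_1z+b_2z^2+\cdots$ with $b_1>0$; see \cite{Hu, BB}. Our convention is that $U$ is a homomorphism for composition and that $U(z+\eps\xi)=1+\eps L(\xi)+O(\eps^2)$. Thus $U(sz)=s^{L_0}$, and for a smooth family in either group,
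\begin{equation}\label{eqn:dU}
\partial_uU(f_u)=L(\partial_uf_u\circ f_u^{-1})\,U(f_u)=U(f_u)\,L(\partial_uf_u/f_u').
\end{equation}
Because the central charge is $0$, a polynomial $\xi$ satisfies
\begin{equation}\label{eqn:AdU}
L(\xi)U(f)=U(f)L(f^*\xi),\qquad f^*\xi=(\xi\circ f)/f',
\end{equation}
where $f^*\xi$ is expanded at $\infty$.

A \emph{marked hull} is a pair $\fx=(f,x)$, where $f$ maps $\HH$ conformally onto the complement in $\HH$ of a bounded set, $f(z)=z+O(1)$ at $\infty$, and $x_1>\dots>x_k$ are real. We regard $\fx$ as the domain $f(\HH)$ with the marked prime ends $f(x_j)$, so we identify $(f,x)$ with $(f(\,\cdot+u),x-u)$. Define
\begin{equation*}
\Psi(\fx)=U(f)G(x)\in\overline{\cK^k}.
\end{equation*}
This respects the identification, and $\Psi(s\fx)=s^{L_0}\Psi(\fx)$ for a dilation by $s>0$.

Let $\rho$ be a real analytic germ with $\rho(0)=0$ and $\rho'(0)>0$. For small $s$, applying $z\mapsto\rho(sz)$ to the removed set and the marked prime ends gives a marked hull $\rho(s\fx)$. In what follows, $\sim$ denotes equality of asymptotic series in $s^{1/3}$ and $\log s$ as $s\downarrow0$, in each weight space. The next lemma and Proposition \ref{prop:sewing} are forms of the sewing identities in \cite{Hu, BB}. We include proofs because our hulls are arbitrary and our modules may be logarithmic.

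\begin{Lemma}\label{lem:coord}
We have $\Psi(\rho(s\fx))\sim U(\rho)s^{L_0}\Psi(\fx)$.
\end{Lemma}
\begin{proof}
We may assume $\rho'(0)=1$ and $f(z)=z+O(1/z)$. Put $\rho^s(z)=\rho(sz)/s$, which is holomorphic in $s$ with $\rho^0(z)=z$. Let $\fx^s=(f_s,x_s)$ be the image of $\fx$ under $\rho^s$, with $f_s(z)=z+O(1/z)$. Then $\rho(s\fx)=s\fx^s$.

By Schwarz reflection, $h_s=f_s^{-1}\circ\rho^s\circ f$ extends conformally to any fixed large disc when $s$ is small, and $x_s=h_s(x)$. Thus $h_s$ inside and $f_s$ outside solve the welding problem
\begin{equation}\label{eqn:weld}
f_s\circ h_s=\rho^s\circ f
\end{equation}
along a large circle. Both extend holomorphically in $s$ to a neighborhood of $0$. To see this, cut off $\rho^s\circ f-f$ outside a neighborhood of the circle, and apply the Ahlfors--Bers theorem \cite{AB} to the Beltrami coefficient of the resulting perturbation of $f$.

Let $\xi_s=\partial_s\rho^s\circ(\rho^s)^{-1}$. It has the form $\sum_{n\geq1}c_ns^{n-1}z^{n+1}$. Differentiating \eqref{eqn:weld} gives
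\begin{equation*}
f_s^*\xi_s=\partial_sf_s/f_s'+\partial_sh_s\circ h_s^{-1}
\end{equation*}
near the circle. The first term contains only negative powers of $z$, and the second only non-negative powers. For any $\xi$ holomorphic on a sufficiently large disc, split the Laurent series of $f_s^*\xi$ on the circle in this way as $\eta^-+\eta^+$, and put
\begin{equation*}
D_s(\xi)=U(f_s)\Big(L(\eta^-)+\sum_j\eta^+(x_{s,j})\partial_j\Big)G(x_s).
\end{equation*}
By \eqref{eqn:dU}, we have $\partial_s\Psi(\fx^s)=D_s(\xi_s)$. If $\xi$ is a polynomial, then so is $\eta^+$, and \eqref{eqn:Ward} and \eqref{eqn:AdU} give $D_s(\xi)=L(\xi)\Psi(\fx^s)$.

Each component of $D_s(\xi)$ is bounded by a constant times the supremum of $|\xi|$ on a fixed disc. Also, $\xi_s$ is a polynomial in $z$ up to any given order in $s$. So the Taylor series of $\Psi(\fx^s)$ satisfies $\partial_s\Psi=L(\xi_s)\Psi$, with constant term $\Psi(\fx)$. By \eqref{eqn:dU}, the unique formal solution is $U(\rho^s)\Psi(\fx)$. Finally, $s^{L_0}U(\rho^s)=U(\rho)s^{L_0}$.
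\end{proof}

\subsection{The sewing formula}

Let $\bS=\{0<\mathrm{Im}\,w<1\}$, which we identify with $\HH$ by $z=e^{\pi w}$.

\begin{Definition}
An \emph{in-state} with $k$ legs is a simply connected domain in $\bS$ with $k$ distinct marked prime ends, subject to two conditions. To the right of some line $\mathrm{Re}\,w=b$, it coincides with $\bS$ and has no marked points; we then say that it \emph{lies left of} $b$. To the left of some other vertical line, it is a union of finitely many horizontal half-strips, possibly none, without marked points. An \emph{out-state} is the image of an in-state under a rotation by $\pi$ preserving $\bS$. A state is \emph{flat} if its domain is $\bS$ and its marked points lie on the lower edge.
\end{Definition}

An in-state $\fx$ is a marked hull in the coordinate $z$, so $\Psi(\fx)$ is defined. Translation to the left by $t$ is dilation by $e^{-\pi t}$. A flat in-state is given by a tuple $x$ of positive numbers, and then $\Psi(\fx)=G(x)$.

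For an out-state $\fy$ with $l$ legs, choose a conformal map $\rho$ from its domain onto $\HH$ with $\rho(0)=0$ and $\rho'(0)=1$ which sends the marked points to positive numbers $y_1>\dots>y_l$. Put $\Theta_\fy=\Theta_y\circ U(\rho)$. For a flat out-state we take $\rho(z)=z$.

Suppose $\fx$ lies left of a vertical line, $\fy$ lies right of it, and $k+l$ is even. The intersection of the two domains is then a polygon with $l+k$ marked points. Let $Z(\fx,\fy)\in\TL(k,l)$ be the value of $Z$ on this polygon, after bending.

\begin{Proposition}\label{prop:sewing}
For $R>0$ with $R\notin\frac13\ZZ$, we have as $s\downarrow0$
\begin{equation*}
Z(s\fx,\fy)=\Theta_\fy\big(s^{L_0}\Psi(\fx)_{<R}\big)+O(s^R).
\end{equation*}
\end{Proposition}
\begin{proof}
We use the notation of the previous proof. The map $\rho$ sends the polygon to the marked hull $s\fx^s$, with the extra marked points $y$. This hull is uniformized by $g_s(z)=sf_s(z/s)$. Put $y(s)=g_s^{-1}(y)$, which is analytic in $s$ with $y(0)=y$. By Proposition \ref{prop:Z} and \eqref{eqn:OPE},
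\begin{equation}\label{eqn:sew1}
Z(s\fx,\fy)=\pi_0G(y(s),sx_s)=\Theta_{y(s)}\big(s^{L_0}G(x_s)_{<R}\big)+O(s^R).
\end{equation}

Let $\eta_s=\partial_sg_s/g_s'$. It involves only negative powers of $z$, and only finitely many of them up to any given order in $s$. We have $\partial_sy_j(s)=-\eta_s(y_j(s))$. So by \eqref{eqn:Ward2}, the Taylor series $\lambda_s$ of the linear map $\Theta_{y(s)}$ satisfies $\partial_s\lambda_s=\lambda_s\circ L(\eta_s)$, with $\lambda_0=\Theta_y$. By \eqref{eqn:dU}, the series $\Theta_y\circ U(g_s)$ solves the same problem, so it equals $\lambda_s$.

Since $U(g_s)s^{L_0}=s^{L_0}U(f_s)$, we conclude from \eqref{eqn:sew1} and Lemma \ref{lem:coord} that
\begin{equation*}
Z(s\fx,\fy)\sim\Theta_y\big(s^{L_0}U(f_s)G(x_s)\big)=\Theta_y\big(\Psi(\rho(s\fx))\big)\sim\Theta_y\big(U(\rho)s^{L_0}\Psi(\fx)\big).
\end{equation*}
In the last series, $\Psi(\fx)_h$ contributes $s^h$ times a polynomial in $\log s$.
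\end{proof}

\section{Transfer matrices and exploration}\label{sec:lattice}

We now turn to the lattice. The goal of this section is to write powers of the transfer matrix as averages over tight families of lattice polygons.

\subsection{Transfer matrices}

Fix a Temperley--Lieb module $M$. Let $\delta=2/(\sqrt3(N+1))$, and consider the sites
\begin{equation*}
\delta(j+ae^{\pi i/3}),\qquad j\in\ZZ,\quad0\leq a\leq N+1.
\end{equation*}
They fill the closure of $\bS$. The sites with a given $j$ form \emph{row $j$}, along which $j\delta\leq\mathrm{Re}\,w\leq j\delta+1/\sqrt3$. The sites with $a=0$ are white. Those with $a=N+1$ are white if $M$ is even and black if $M$ is odd. All other sites are \emph{free} and are colored at random.

The coloring of a row is recorded by the set $\sigma$ of neighboring pairs in the row that have different colors. So $\sigma$ is a subset of an $(N+1)$-element set, $|\sigma|$ has the parity of $M$, and exchanging the two colors has no effect on what follows. The interfaces between consecutive rows $\sigma$ and $\sigma'$ form a diagram $\alpha\in D(|\sigma|,|\sigma'|)$. Define
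\begin{equation*}
E_N(M)=\bigoplus_\sigma M(|\sigma|),\qquad T_N(\sigma,m)=\EE(\sigma',\alpha m),
\end{equation*}
where the expectation is over the new row $\sigma'$. We often write $E_N$ and $T$. Since closed loops have weight $1$, the power $T^n$ is given by the same formula for the random diagram between rows $0$ and $n$. For $M=S_d$, the space $E_N$ is the usual dilute standard module with $d$ defects.

Choose a surjection onto $M$ from a finite sum of representable modules. Give $M(k)$ the quotient of the $\ell^1$ norm in the basis of diagrams, and give $E_N$ the $\ell^1$ sum of these norms. Every diagram acts as a contraction, and hence so does $T$. Also $\dim M(k)\leq C2^k$. For $M*M'$ we use the product of the chosen surjections, so that $\|m\cdot m'\|\leq\|m\|\,\|m'\|$.

A \emph{lattice in-state} $\fa$ is a lattice polygon made of free hexagons which coincides with the whole strip, with its boundary colors, from some row onward. Suppose this holds from row $0$ onward and that $\fa$ has $k$ marked points, or legs. The interfaces to the left of row $0$ give a random diagram $\alpha\in D(k,|\sigma|)$, where $\sigma$ is the coloring of row $0$. For $m\in M(k)$, put
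\begin{equation*}
|\fa,m\rangle=\EE(\sigma,\alpha m)\in E_N .
\end{equation*}
Lattice out-states are defined by rotation. An out-state $\fb$ with $l$ legs which coincides with the strip up to row $0$ gives a contraction
\begin{equation*}
\langle\fb|:E_N\rightarrow M(l),\qquad(\sigma,m)\mapsto\EE[\alpha m\mid\text{row $0$ is }\sigma],
\end{equation*}
where now $\alpha\in D(|\sigma|,l)$ is formed by the interfaces to the right of row $0$. Let $\tau_n$ be translation to the left by $n$ rows. By independence,
\begin{equation}\label{eqn:Markov}
T^n|\fa,m\rangle=|\tau_n\fa,m\rangle,\qquad\langle\fb|\fa,m\rangle=P(\fa,\fb)m,
\end{equation}
where $P(\fa,\fb)\in\TL(k,l)$ is the value of $P$ on the intersection of $\fa$ and $\fb$.

Convergence of lattice states means Carath\'eodory convergence to a continuum state, with the two vertical lines in the definition of a state chosen independently of $N$. If $\fa_N\to\fx$ and $\fb_N\to\fy$, and a fixed piece of the strip separates them, then their intersections converge as marked domains. Indeed, near each end the map comparing the two uniformizations extends by Schwarz reflection, so it converges also at the marked points. By Theorem \ref{thm:LPW} and Remark \ref{rem:rough},
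\begin{equation}\label{eqn:PtoZ}
P(\fa_N,\fb_N)\longrightarrow Z(\fx,\fy).
\end{equation}

\subsection{Exploration}

We use the RSW estimates and the van den Berg--Kesten inequality \cite{Gr}. We also use that the probability of three disjoint arms of alternating colors across a half-plane annulus with radii $\eta<\eta'$ is $O((\eta/\eta')^2)$ \cite{SW, No}.

\begin{Lemma}\label{lem:tail}
Fix $t>0$ and suppose $n\delta\geq t$. The number $k$ of interface segments which cross from row $1$ to row $n$ satisfies $\EE\,2^k\leq C(t)$ for all large $N$.
\end{Lemma}
\begin{proof}
The colors between consecutive crossing interfaces alternate. So there are at least $\lfloor(k-1)/2\rfloor$ disjoint black paths of free sites from row $1$ to row $n$. By RSW, we can divide row $1$ into a number $p=p(t)$ of segments such that each is joined to row $n$ by a black path of free sites with probability less than $1/8$. By the van den Berg--Kesten inequality, there are $j$ disjoint such paths with probability at most $(j+1)^p8^{-j}$.
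\end{proof}

\begin{Lemma}\label{lem:explore}
Let $n_0=\lceil1/\delta\rceil$ and $n\geq n_0+2$.
\begin{enumerate}
\item For every $\sigma$, there are a random lattice in-state $\fa$ and a random diagram $\alpha$ such that
\begin{equation*}
T^n(\sigma,m)=\EE\,|\tau_n\fa,\alpha m\rangle .
\end{equation*}
The domain of $\fa$ contains the rows $j>n_0$ and avoids the rows $j\leq0$.
\item There are a random lattice out-state $\fb$, a random diagram $\alpha$, and a random row $\sigma$ such that for all $u\in E_N$,
\begin{equation*}
T^nu=\EE\big(\sigma,\alpha\langle\tau_{-n}\fb|u\rangle\big).
\end{equation*}
The domain of $\fb$ contains the rows $j<-n_0$ and avoids the rows $j\geq0$.
\item For every $\eta>0$, there is a class $\cC_\eta$ of lattice states with the following properties. For large $N$, the states in (1), for every $\sigma$, and the state in (2) belong to $\cC_\eta$ with probability at least $1-\eta$. The number of legs is bounded on $\cC_\eta$, and every sequence in $\cC_\eta$ with $N\to\infty$ has a convergent subsequence.
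\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Color row $0$ according to $\sigma$. Follow each interface that leaves row $0$ to the right, revealing the hexagons it meets. Stop it when it returns to row $0$, or when the next hexagon to be revealed lies in row $n_0+1$. Call the stopping points of the second kind \emph{tips}, and let $k$ be their number. The explored interfaces form a diagram $\alpha\in D(|\sigma|,k)$.

Let $\fa$ be the component of the unrevealed free hexagons that contains row $n_0+1$. It is simply connected, because the revealed hexagons, row $0$, and the two boundary lines form a connected set. The explored interfaces cut the slab between rows $0$ and $n_0$ into regions, each of which meets row $n_0$ in at most one segment. The remaining boundary of such a region is therefore connected and has no color change. So all known hexagons in a region have the same color, and the color along $\partial\fa$ changes exactly at the $k$ tips.

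Given the exploration, the colors inside $\fa$ are still independent and uniform. An interface in $\fa$ can leave it only through a tip. Hence the diagram between rows $0$ and $n$ is the diagram between the tips and row $n$, composed with $\alpha$. Taking conditional expectations proves (1).

(2) Reveal row $n$, call it $\sigma$, and apply the same exploration from right to left.

(3) By rotation, it suffices to treat (1), uniformly in $\sigma$. Each tip is the end of an interface segment crossing from row $1$ to row $n_0$, and these segments do not depend on $\sigma$. So Lemma \ref{lem:tail} gives $k_0$ such that $k\leq k_0$ with probability at least $1-\eta/3$.

A tip within distance $\eta'$ of the upper or lower edge gives a monochromatic arm of free sites from the corresponding end of row $n_0$ to a fixed distance. By RSW, this has probability at most $\eta/3$ if $\eta'$ is small. Away from these ends, two tips within distance $\eta''$ of each other give three arms of alternating colors in the half-plane to the left of row $n_0$. Covering the row by $O(1/\eta'')$ discs, we see that this has probability $O(\eta''/\eta'^2)$. This is at most $\eta/3$ if $\eta''$ is small.

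Let $\cC_\eta$ consist of the explored states with at most $k_0$ tips, all at distance at least $\eta'$ from the edges and at least $\eta''$ from each other. Start a Brownian motion at $3+i/2$. With probability bounded below, it reaches row $n_0$ between two given consecutive tips and then runs around one of them along a half-circle on the left side of the row. It must then leave $\fa$ through the arc between those tips. So every arc between marked points has harmonic measure bounded below. By Montel's theorem and the Carath\'eodory kernel theorem, every sequence in $\cC_\eta$ has a subsequence converging to an in-state, with distinct marked points.
\end{proof}

The first consequence is that vectors of lattice states depend only on their conformal limits, in the strong sense of the norm on $E_N$.

\begin{Lemma}\label{lem:cont}
Suppose lattice in-states $\fa_N$ and $\fa_N'$ lie left of $-2$ and converge to the same in-state. Then $\big\||\fa_N,m\rangle-|\fa_N',m\rangle\big\|\rightarrow0$ for every $m$.
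\end{Lemma}
\begin{proof}
By \eqref{eqn:Markov} and Lemma \ref{lem:explore}(2), applied to the last $n_0+2$ rows before row $0$, the norm in question is at most
\begin{equation*}
\EE\,\big\|\big(P(\fa_N,\fb)-P(\fa_N',\fb)\big)m\big\| .
\end{equation*}
The integrand is at most $2\|m\|$. It tends to $0$ uniformly for $\fb\in\cC_\eta$, since otherwise a convergent subsequence of out-states would contradict \eqref{eqn:PtoZ}. So the upper limit is at most $2\eta\|m\|$ for every $\eta>0$.
\end{proof}

\section{Main results on scaling limits and fusion}\label{sec:main}

In this section, we prove Theorem \ref{thm:main}. Throughout, $R>0$ and $R\notin\frac13\ZZ$. Let $\Pi_N$ be the spectral projection of $T_N$ onto $E_N^{<R}(M)$, the part with eigenvalues of modulus greater than $e^{-\pi\delta R}$.

\subsection{The scaling limit of a Temperley--Lieb module}

\begin{Theorem}\label{thm:limit}
Let $W=\Phi(M)$. For all large $N$, there are isomorphisms $J_N:E_N^{<R}(M)\rightarrow W_{<R}$ with the following properties.
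\begin{enumerate}
\item $J_N\,\dfrac{1-T_N}{\pi\delta}\,J_N^{-1}\rightarrow L_0$.
\item If lattice in-states $\fa_N$ coincide with the strip from row $0$ onward and converge to $\fx$, then $J_N\Pi_N|\fa_N,m\rangle\rightarrow(\Psi(\fx)\otimes m)_{<R}$.
\end{enumerate}
\end{Theorem}

By Lemma \ref{lem:span}(1), property (2) determines $J_N$ up to an automorphism of $W_{<R}$ tending to the identity.

\begin{proof}
A sequence converges if it has the same limit along every non-principal ultrafilter. So fix such an ultrafilter $\cU$ on the set of $N$. Let $\widehat E$ be the Banach space of bounded sequences $u=(u_N)$ with $u_N\in E_N$, modulo those with $\lim_\cU\|u_N\|=0$. Its norm is $\lim_\cU\|u_N\|$, and bounded sequences of operators act on it.

\emph{Step 1: A semigroup.} Let $\fx$ be an in-state lying left of $-2$ which is the limit along $\cU$ of lattice in-states $\fa_N$. By Lemma \ref{lem:cont}, the vector
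\begin{equation*}
|\fx,m\rangle=(|\fa_N,m\rangle)_N\in\widehat E
\end{equation*}
is independent of the choice of $\fa_N$. By the same lemma and a diagonal argument, it depends continuously on $\fx$ under translations, and on limits of states from a class $\cC_\eta$. Let $\widehat E_0$ be the closed span of these vectors.

If $n_N\delta\to t\geq0$, then by \eqref{eqn:Markov}, the operator $(T^{n_N})_N$ sends $|\fx,m\rangle$ to $|e^{-\pi t}\fx,m\rangle$. So its restriction $S_t$ to $\widehat E_0$ depends only on $t$. The $S_t$ form a strongly continuous contraction semigroup.

Similarly, let $\fy$ be an out-state lying right of $1$ which is a limit of lattice states $\fb_N$. Put $\langle\fy|u\rangle=\lim_\cU\langle\fb_N|u_N\rangle$ for $u\in\widehat E_0$. By \eqref{eqn:Markov} and \eqref{eqn:PtoZ},
\begin{equation}\label{eqn:pairing}
\langle\fy|\fx,m\rangle=Z(\fx,\fy)m .
\end{equation}
In particular, the contraction $\langle\fy|$ does not depend on the choice of $\fb_N$.

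\emph{Step 2: Compactness and separation.} Let $n_*=\lceil5/\delta\rceil$, and let $S=(T^{n_*})_N$ act on all of $\widehat E$. We claim that $S$ is compact with image in $\widehat E_0$.

Fix $\eta>0$ and consider the vectors $(|\tau_{n_*}\fa_N,m_N\rangle)_N$ with $\fa_N\in\cC_\eta$ and $\|m_N\|\leq1$. They lie in $\widehat E_0$, and they form a totally bounded set by Lemma \ref{lem:explore}(3) and the continuity in Step 1. Choose an $\eta$-net $u^1,\dots,u^p$ for this set. For $\cU$-almost all $N$, every vector $|\tau_{n_*}\fa,m\rangle$ with $\fa\in\cC_\eta$ and $\|m\|\leq1$ is within $2\eta$ of some $u_N^j$, since otherwise the exceptions would define a vector missed by the net.

The unit ball of $E_N$ is the convex hull of the vectors $(\sigma,m)$ with $\|m\|\leq1$. So by Lemma \ref{lem:explore}(1), $T^{n_*}$ maps it into the $3\eta$-neighborhood of the convex hull of $0$ and the $u_N^j$. Hence $S$ maps the unit ball of $\widehat E$ into the closed $3\eta$-neighborhood of a compact subset of $\widehat E_0$. This proves the claim.

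Next, Lemma \ref{lem:explore}(2) gives
\begin{equation*}
\|T^{n_*}u_N\|\leq\eta\|u_N\|+\sup_{\fb\in\cC_\eta}\|\langle\tau_{-n_*}\fb|u_N\rangle\| .
\end{equation*}
Out-states that attain this supremum converge along $\cU$. Letting $\eta\to0$, we obtain
\begin{equation}\label{eqn:separate}
\|Su\|\leq\sup_\fy\|\langle\fy|u\rangle\|\qquad(u\in\widehat E_0).
\end{equation}

\emph{Step 3: The spectral subspaces.} Assume for the moment that $S$ has no eigenvalue of modulus $e^{-5\pi R}$, which excludes only countably many $R$. Let $\Pi$ be the spectral projection of $S$ for the eigenvalues of larger modulus. Its image $X$ is a finite-dimensional subspace of $\widehat E_0$, and it is spanned by the vectors $\Pi|\fx,m\rangle$. On $X$ we have $S_t=e^{-\pi t\Lambda}$, where the eigenvalues of $\Lambda$ have real part less than $R$. On $(1-\Pi)\widehat E_0$, the spectral radius of $S_5=S$ is less than $e^{-5\pi R}$. Therefore
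\begin{equation}\label{eqn:expand}
S_tu=e^{-\pi t\Lambda}\Pi u+O(e^{-\pi Rt})\qquad(u\in\widehat E_0,\ t\to\infty).
\end{equation}

Let $u$ be a finite linear combination of vectors $|\fx,m\rangle$, and let $\psi\in\overline W$ be the same combination of the vectors $\Psi(\fx)\otimes m$. By \eqref{eqn:pairing} and Proposition \ref{prop:sewing},
\begin{equation*}
\langle\fy|S_tu\rangle=\Theta_\fy(e^{-\pi tL_0}\psi_{<R})+O(e^{-\pi Rt}).
\end{equation*}
A finite sum of terms $t^je^{-\pi t\lambda}$ with $\mathrm{Re}\,\lambda<R$ can be $O(e^{-\pi Rt})$ only if it vanishes. Comparing with \eqref{eqn:expand}, we get
\begin{equation}\label{eqn:match}
\langle\fy|e^{-\pi t\Lambda}\Pi u\rangle=\Theta_\fy(e^{-\pi tL_0}\psi_{<R})\qquad\text{for all $t$ and $\fy$.}
\end{equation}

If $\psi_{<R}=0$, then \eqref{eqn:match} and \eqref{eqn:separate} give $S\Pi u=0$, so $\Pi u=0$. Conversely, suppose $\Pi u=0$. Taking $\fy$ flat and separating the exponents in \eqref{eqn:match}, we find $\Theta_y(\psi_h)=0$ for all $h<R$ and all $y$ with $y_l>e^\pi$. By analyticity this holds for all $y$, so $\psi_{<R}=0$ by Lemma \ref{lem:span}(2). Thus
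\begin{equation*}
J:X\rightarrow W_{<R},\qquad\Pi|\fx,m\rangle\mapsto(\Psi(\fx)\otimes m)_{<R},
\end{equation*}
is well defined and injective. It is surjective by Lemma \ref{lem:span}(1), because dilating flat states separates the homogeneous components of $G(x)$. Since $\Psi(s\fx)=s^{L_0}\Psi(\fx)$, we have $J\Lambda=L_0J$.

As $R$ can be arbitrarily large, all non-zero eigenvalues of $S$ have the form $e^{-5\pi h}$ with $h\in\frac13\ZZ$. So the temporary assumption on $R$ always holds. Note also that the maps $J$ for different $R$ are restrictions of one another.

\emph{Step 4: Return to finite $N$.} If $z-S$ is invertible, then $z-T^{n_*}$ is uniformly bounded below for $\cU$-almost all $N$, since otherwise $S$ would have an eigenvector with eigenvalue $z$. As $E_N$ is finite dimensional, $z-T^{n_*}$ then has a uniformly bounded inverse. By compactness, this holds simultaneously for all $z$ in a neighborhood of the circle $|z|=e^{-5\pi R}$. The contour integral for spectral projections now gives $\Pi=(\Pi_N)_N$. So $X$ is the ultraproduct of the spaces $E_N^{<R}$, and these have dimension $\dim W_{<R}$ for $\cU$-almost all $N$.

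Independently of $\cU$, choose flat in-states $x^j$ lying left of $-2$, and vectors $m^j$, such that the $(G(x^j)\otimes m^j)_{<R}$ form a basis of $W_{<R}$. Choose lattice approximations $\fa_N^j$. The vectors $\Pi_N|\fa_N^j,m^j\rangle$ form a basis of $E_N^{<R}$ for $\cU$-almost all $N$. Since $\cU$ is arbitrary, they do so for all large $N$. Let $J_N$ send this basis to the chosen basis of $W_{<R}$. Then $(J_N)_N=J$ for every $\cU$.

It follows that $B_N=J_NT_NJ_N^{-1}$ satisfies $B_N^{n_N}\to e^{-\pi tL_0}$ whenever $n_N\delta\to t\geq0$. So the convergence is uniform for bounded $t$. In the identity
\begin{equation*}
\frac{1-B_N}{\delta}\cdot\delta\sum_{j<n_0}B_N^j=1-B_N^{n_0},
\end{equation*}
the second factor tends to the invertible operator $\int_0^1e^{-\pi tL_0}dt$, and the right side tends to $1-e^{-\pi L_0}$. This proves (1). Part (2) holds by the definition of $J$ for states lying left of $-2$. The general case follows by applying $T^{n_*}$ and then $e^{5\pi L_0}$.
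\end{proof}

\subsection{Junctions and intertwining operators}

Let $M_1,\dots,M_r$ be Temperley--Lieb modules, with $r\geq1$, and put $M=M_1*\dots*M_r$. A \emph{lattice junction} is a simply connected union $\Sigma_N$ of free hexagons with two properties. It coincides with the whole strip from row $0$ onward. Up to some row $-n_N$, it consists of $r$ disjoint horizontal lattice strips, which have $N_1,\dots,N_r$ free sites per row when listed from the bottom.

The boundary of $\Sigma_N$ has $r+1$ components. We color the lowest one white, and we give the two sides of the $j$th strip different colors exactly when $M_j$ is odd. The \emph{amplitude} of the junction is the multilinear contraction
\begin{align*}
A_N:E_{N_1}(M_1)\times\dots\times E_{N_r}(M_r)&\rightarrow E_N(M)\\
\big((\sigma_1,m_1),\dots,(\sigma_r,m_r)\big)&\mapsto\EE\big(\sigma,\alpha(m_1\cdots m_r)\big).
\end{align*}
Here row $-n_N$ is colored according to the $\sigma_j$, row $0$ has the random coloring $\sigma$, and $\alpha$ is the diagram of interfaces between these two rows.

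Suppose that $n_N\delta$ converges, and that $\Sigma_N$ converges to a domain $\Sigma$ whose $r$ incoming strips have positive widths $\ell_j$. Let $w\mapsto\ell_jw+c_j$ be the map from $\bS$ onto the $j$th strip which sends the limit of row $0$ to the limit of row $-n_N$. Let $f$ be the conformal map from $\HH$ onto $e^{\pi\Sigma}$ such that $f(z)=z+O(1)$ and the incoming ends correspond to points $z_1>\dots>z_r=0$. By Schwarz reflection, the formula
\begin{equation*}
\rho_j(e^{\pi w})=f^{-1}\big(e^{\pi(\ell_jw+c_j)}\big)-z_j
\end{equation*}
defines real analytic germs with $\rho_j(0)=0$ and $\rho_j'(0)>0$. We identify $\Phi(M)$ with $\Phi(M_1)\boxtimes\dots\boxtimes\Phi(M_r)$ by Proposition \ref{prop:Phi}(2).

\begin{Theorem}\label{thm:junction}
For all $w_j\in\Phi(M_j)_{<R}$, the vectors $J_N\Pi_NA_N(J_{N_1}^{-1}w_1,\dots,J_{N_r}^{-1}w_r)$ converge to the projection to $\Phi(M)_{<R}$ of
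\begin{equation}\label{eqn:block}
U(f)\,\cY\big(U(\rho_1)w_1,z_1\big)\cdots\cY\big(U(\rho_{r-1})w_{r-1},z_{r-1}\big)\,U(\rho_r)w_r .
\end{equation}
\end{Theorem}
\begin{proof}
We work along an ultrafilter as before, with $A=(A_N)_N$. Let $\Delta(w_1,\dots,w_r)$ be the difference between $J\Pi A(J^{-1}w_1,\dots,J^{-1}w_r)$ and the projection of \eqref{eqn:block}. The maps $J$ are compatible with increasing $R$. So it is enough to show that $\Delta$ vanishes on homogeneous vectors whose weights have sum less than $R$.

In the $j$th strip, take a flat in-state $x^{(j)}$ lying left of $-2$ and a vector $m_j$. Put $\psi_j=G(x^{(j)})\otimes m_j$. By \eqref{eqn:expand}, for $s_j\in(0,1]$,
\begin{equation*}
|s_jx^{(j)},m_j\rangle=J^{-1}s_j^{L_0}(\psi_j)_{<R}+O(s_j^R).
\end{equation*}
Apply $J\Pi A$ to these $r$ vectors. Since $A$ is bounded, the result is
\begin{equation}\label{eqn:side1}
J\Pi A\big(J^{-1}s_1^{L_0}(\psi_1)_{<R},\dots,J^{-1}s_r^{L_0}(\psi_r)_{<R}\big)+O(\max_js_j^R).
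\end{equation}

On the other hand, gluing the flat lattice states to $\Sigma_N$ produces a single lattice in-state. Its limit has domain $\Sigma$, and its marked points are the images under $f$ of the points $z_j+\rho_j(s_jx^{(j)})$. So by Theorem \ref{thm:limit}(2), the same result is the projection of
\begin{equation}\label{eqn:side2}
U(f)\,G\big(z_1+\rho_1(s_1x^{(1)}),\dots,z_r+\rho_r(s_rx^{(r)})\big)\otimes m_1\cdots m_r .
\end{equation}
Expand this by \eqref{eqn:OPE}. Lemma \ref{lem:coord} for flat states gives $G(\rho_j(s_jx^{(j)}))\sim U(\rho_j)s_j^{L_0}G(x^{(j)})$. By Proposition \ref{prop:Phi}(2), the vector \eqref{eqn:side2} therefore equals \eqref{eqn:block} with $w_j=s_j^{L_0}(\psi_j)_{<R}$, up to $O(\max_js_j^R)$ in each weight space. Comparing with \eqref{eqn:side1}, we get
\begin{equation*}
\Delta\big(s_1^{L_0}(\psi_1)_{<R},\dots,s_r^{L_0}(\psi_r)_{<R}\big)=O(\max_js_j^R).
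\end{equation*}

The left side is a polynomial in the $s_j^{1/3}$ and $\log s_j$. Put $s_j=b_js$ and let $s\to0$, for arbitrary $b_j\in(0,1]$. This shows that all its terms of total degree less than $R$ in the $s_j$ vanish. Hence $\Delta((\psi_1)_{h_1},\dots,(\psi_r)_{h_r})=0$ whenever $\sum_jh_j<R$. These components span the weight spaces, by Lemma \ref{lem:span}(1) and dilation.
\end{proof}

We now specialize to two junctions. First let $N=N_1+N_2+1$ and $N_1/N\to\ell\in(0,1)$. Placing two rows side by side, with a common boundary site, defines
\begin{align*}
\mu_N:E_{N_1}(M_1)\otimes E_{N_2}(M_2)&\rightarrow E_N(M_1*M_2)\\
(\sigma_1,m_1)\otimes(\sigma_2,m_2)&\mapsto(\sigma_1\sqcup\sigma_2,m_1\cdot m_2).
\end{align*}

\begin{Corollary}\label{cor:fusion}
The scaling limit of $M_1*M_2$ is $\Phi(M_1)\boxtimes\Phi(M_2)$, and
\begin{equation*}
J_N\Pi_N\mu_N(J_{N_1}^{-1}w_1\otimes J_{N_2}^{-1}w_2)\longrightarrow\big(U(f)\,\cY(U(\rho_1)w_1,z_1)\,U(\rho_2)w_2\big)_{<R},
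\end{equation*}
where $f(z)=(z-z_1)^\ell z^{1-\ell}$ and $z_1=e^{\pi\ell/\sqrt3}\ell^{-\ell}(1-\ell)^{\ell-1}$.
\end{Corollary}
\begin{proof}
The map $T_N\mu_N$ is the amplitude of a junction with $n_N=1$, and $J_NT_NJ_N^{-1}\to1$. The limit domain is $\bS$ slit along the horizontal ray ending at $\ell(i+1/\sqrt3)$. The Schwarz--Christoffel formula gives $f$. Its critical point is $(1-\ell)z_1$, and the position of the end of the slit then determines $z_1$.
\end{proof}

The operators $U$ are invertible, so the maps $\mu_N$ determine the tensor product intertwining operator itself.

Next we consider a dent. For small $\eps>0$, let $T_N^{(\eps)}$ be the transfer operator from row $-n_0$ to row $n_0$ with the hexagons centered in $\{w:|e^{\pi w}-1|\leq\eps\}$ forced to be white. Below, $T_N^{-1}$ denotes the inverse of $T_N$ on $E_N^{<R}(M)$.

\begin{Corollary}\label{cor:Ln}
For $w\in\Phi(M)_{<R}$,
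\begin{equation*}
\lim_{\eps\to0}\ \lim_{N\to\infty}\ \eps^{-2}J_NT_N^{-n_0}\Pi_N\big(T_N^{2n_0}-T_N^{(\eps)}\big)T_N^{-n_0}J_N^{-1}w=\Big(\sum_{n\in\ZZ}L_nw\Big)_{<R}.
\end{equation*}
In particular, $L_n:\Phi(M)_{[h]}\rightarrow\Phi(M)_{[h-n]}$ is a limit of lattice operators for all $n$ and $h$.
\end{Corollary}
\begin{proof}
The dented half-plane is mapped onto $\HH$ by $g(z)=z+\eps^2z/(z-1)$. After translating by $n_0$ rows, Theorem \ref{thm:junction} with $r=1$ shows that $T_N^{(\eps)}$ converges to $e^{-\pi L_0}U(g^{-1})U(g)e^{-\pi L_0}$. Here $g^{-1}$ is expanded at $\infty$ and $g$ is expanded at $0$. In each matrix element,
\begin{equation*}
U(g^{-1})=1-\eps^2\sum_{n<0}L_n+O(\eps^4),\qquad U(g)=1-\eps^2\sum_{n\geq0}L_n+O(\eps^4).
\end{equation*}
Since $T_N^{n_0}$ converges to $e^{-\pi L_0}$, the formula follows.
\end{proof}

\begin{Remark}
Take $M=S_1*S_2$, so that $\Phi(M)=\cK_{1,2}\boxtimes\cK_{1,3}$. This module is logarithmic by Theorem \ref{thm:MS}. The nilpotent part of $L_0$ kills its submodule $\cK_{1,2}$, and the quotient $\cK_{1,4}$ is generated in weight $1$. So the limit of $(1-T_N)/\pi\delta$ has a Jordan block with eigenvalue $1$. By Corollary \ref{cor:Ln}, the logarithmic couplings of this and every other staggered module $\Phi(M)$ are limits of lattice quantities.
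\end{Remark}

\subsection{Traces}

Finally, we control the eigenvalues outside the low-lying part.

\begin{Theorem}\label{thm:trace}
If $n_N\delta\to t>0$, then $\mathrm{tr}_{E_N(M)}\,T_N^{n_N}\rightarrow\mathrm{tr}_{\Phi(M)}\,e^{-\pi tL_0}$. In particular, with $q=e^{-\pi t}$,
\begin{equation*}
\mathrm{tr}_{E_N(S_d)}\,T_N^{n_N}\longrightarrow q^{d(d-1)/6}\,\frac{1-q^{d+1}}{\prod_{j\geq1}(1-q^j)} .
\end{equation*}
\end{Theorem}
\begin{proof}
Let $n=\lfloor n_N/4\rfloor$. Conditioning on the colors $\omega$ of rows $1,\dots,n$ gives $T^n=\EE\,T_\omega$, where each $T_\omega$ is a contraction. If $k$ interfaces cross from row $1$ to row $n$, then $T_\omega$ factors through $M(k)$, and so has rank at most $C2^k$. By Auerbach's lemma, a contraction of rank $p$ is a sum of $p$ contractions of rank one. Lemma \ref{lem:tail} therefore gives a finite decomposition
\begin{equation*}
T^n=\sum_ja_j\,u_j\otimes\varphi_j,\qquad\|u_j\|,\|\varphi_j\|\leq1,\quad a_j\geq0,\quad\sum_ja_j\leq C',
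\end{equation*}
with $u_j\in E_N$, $\varphi_j\in E_N^*$, and $C'$ independent of $N$.

The non-zero eigenvalues of $T^n$, with multiplicity, are those of the matrix $(\sqrt{a_ja_{j'}}\,\varphi_j(u_{j'}))_{j,j'}$. Its Hilbert--Schmidt norm is at most $C'$. By Schur's inequality, the eigenvalues $\lambda$ of $T$ satisfy $\sum|\lambda|^{2n}\leq C'^2$. So those with $|\lambda|\leq e^{-\pi\delta R}$ contribute at most $C'^2e^{-\pi\delta Rn_N/2}$ to the trace of $T^{n_N}$. By Theorem \ref{thm:limit}, the contribution of the others tends to the trace of $e^{-\pi tL_0}$ on $\Phi(M)_{<R}$. Now let $R\to\infty$. The last formula follows from Proposition \ref{prop:Phi}(1).
\end{proof}

\section{Conclusion and outlook}\label{sec:outlook}

We have shown that the boundary sector of critical site percolation converges to the part of $\cO_0$ generated by $\cK_{1,2}$ under tensor products and cokernels. The convergence holds for the modules, for the Virasoro action on them, and for the intertwining operators that define their tensor products. Since $\Phi$ is fully faithful on each parity, the limit also retains all homomorphisms between lattice modules of the same parity. Several natural questions remain open here.

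First, we have not realized the Kac modules $\cK_{r,s}$ with $r>1$. On the square lattice these should come from boundary seams \cite{PRZ, MRR}, which change the weights of loops near the boundary. They are not covered by Theorem \ref{thm:LPW}. A lattice proof of the formula $\cK_{r,1}\boxtimes\cK_{1,s}\cong\cK_{r,s}$ from \cite{MS} would require connection probabilities for such boundary conditions. We have also obtained the $L_n$ from macroscopic dents, and we have not compared them with the local expressions of Koo and Saleur \cite{KoS}.

Second, our probabilistic inputs are only independence, arm estimates, and Theorem \ref{thm:LPW}. In view of the recent preprint \cite{OAI} on conformal invariance for the square lattice, we expect the argument to apply to bond percolation. For loop weights other than $1$, the exploration would have to keep track of ratios of partition functions, and the sewing formula would acquire the conformal anomaly.

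Finally, one can sew junctions and their mirror images into arbitrary bordered surfaces. This should express percolation probabilities in every finitely connected domain as series of higher genus conformal blocks for the modules $\Phi(M)$. Theorem \ref{thm:trace} treats the annulus. In general, convergence of these series appears to need bounds on the norms of the spectral projections as $R\to\infty$, which our compactness argument does not provide.

\end{document}
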